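\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\Pro}{\mathcal P}
\newcommand{\En}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Hamiltonian chains coupled by collision]{Ergodicity and mixing for infinite Hamiltonian chains coupled by collision}
\author{Claude}
\date{Autonomous unpublished manuscript}
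\keywords{Infinite Hamiltonian systems, locally confined particles, Gibbs states, mixing}
\subjclass[2020]{37A25, 37A60, 37D40, 82C05}

\begin{abstract}
Limit laws for collisions in infinite lattices of confined particles have been obtained by replacing the mechanics with expanding maps, which conserve no energy. We study instead an infinite, translation invariant Hamiltonian chain. Each particle is confined to a circle and exchanges energy with its two neighbours through smooth elastic collisions. We prove that for a $C^\infty$-generic collision law the Gibbs state is ergodic, and mixing of all orders, at every temperature. There is no noise, and the interaction is neither weak nor rare. As a consequence, the collisions at a given site have the equilibrium statistics along almost every trajectory. The main step is an integration by parts along stable and unstable directions whose cost is controlled uniformly in the number of particles.
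\end{abstract}
\maketitle

\section{Introduction}
Locally confined gases are among the most promising mechanical systems for a derivation of thermodynamic behaviour from the equations of motion. Each particle stays in its own cell, and energy travels only through collisions between neighbours. Bunimovich, Liverani, Pellegrinotti and Suhov \cite{BLPS92} proved ergodicity for finite systems of this kind, and Gaspard and Gilbert \cite{GG08} proposed them as models for Fourier's law; see also \cite{BGNST,DL11,O19}. Thermodynamics, however, concerns the infinite system. To reach it, Keller and Liverani \cite{KL09} replaced the particles by expanding maps coupled by collision and proved that the resulting lattice is mixing. Building on this, Bahsoun and Phalempin \cite{BP24} obtained exponential and compound Poisson laws for rare collisions at one site. Their motivation is the model of \cite{GG08}, which they point out is beyond the reach of transfer operators.

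A mechanical version of this theory meets an obstacle at its first step: one needs to know that an \emph{infinite Hamiltonian} lattice, with a \emph{fixed} interaction, is mixing. The classical examples of infinite Hamiltonian systems with an ergodic Gibbs state are free, linear or integrable, or are local perturbations of a free gas \cite{VS71,AGL75,LL75,Mc95,GLR82}. In them local information is carried off to infinity. Confined particles have no such mechanism. Nor is it enough that all finite pieces of the lattice be ergodic, since a finite piece imitates the infinite system only for a time comparable to its size. We know of no published proof of ergodicity for an infinite Hamiltonian lattice of confined, colliding particles.

We give such a proof for a Hamiltonian counterpart of the model of \cite{KL09,BP24}. As in those works, every site carries one collision zone for each neighbour, and two neighbours interact, strongly, only when both are in the matching zones. The collisions are elastic. They are a smooth version of the collisions between hard balls that run on crossing tracks. We prove that for a generic collision law the infinite chain is ergodic and mixing of all orders at every temperature, and we deduce the almost sure statistics of the collisions at a site.

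Several earlier ideas enter. Smoothing a billiard by doubling its table goes back to Birkhoff and Arnold, see \cite{Ko16}, and our configuration spaces are related to the nonpositively curved manifolds of \cite{AS92}. As in \cite{BP24}, orbits that avoid a collision are studied through the decoupled dynamics. Integration by parts along unstable directions is familiar from linear response \cite{Ru97}, and our formula for the unstable divergence is a finite time relative of that of Ni and Tong \cite{NT}. The commutator step resembles the one used for systems with conservative noise \cite{FFL94,LO96}, and the passage to multiple mixing follows the pattern of \cite{Ma78}. Two ingredients are new. The first is a bound on the unstable divergence that is uniform in the number of particles and needs no lower bound on the Lyapunov exponents. The second is a version of Hopf's argument that tolerates a logarithmic growth of this bound in time.

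Section \ref{sec:set} describes the model, states Theorems \ref{thm:main1}, \ref{thm:main2} and \ref{thm:main3}, and gives an example and an outline of the proofs. The three theorems are proved in sections \ref{sec:pf1}, \ref{sec:pf2} and \ref{sec:pf3}. The uniform bound on the unstable divergence is proved in section \ref{sec:aux}.

\section{Setting and statement of the main results}\label{sec:set}
Let $\TT=\RR/\ZZ$ and fix $0<r_0<r_1<\eps<1/8$. The particle at site $x\in\ZZ$ has position $q_x\in\TT$. Its collision zones, for the right and for the left neighbour, are
$$A_+=[\tfrac14-\eps,\tfrac14+\eps],\qquad A_-=[\tfrac34-\eps,\tfrac34+\eps].$$
Let $\rho$ be the distance in $\TT^2$ to $(\frac14,\frac34)$, and let $\vartheta$ be the polar angle about this point. Let $\Sigma$ be the closed surface obtained by gluing two copies of $\{\rho\ge r_0\}$, the \emph{sheets}, along $\{\rho=r_0\}$. Near this circle we use the smooth coordinates $(\pm\sqrt{\rho-r_0},\vartheta)$. We call $\mathcal N=\{\rho<\eps\}\subset\Sigma$ the \emph{neck}.

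A \emph{collision law} is an element of
$$\Pro=\Big\{\kappa\in C^\infty([r_0,\infty)):\ \kappa\ge0,\ \kappa(r_0)>0,\ \kappa|_{[\eps,\infty)}=0,\ \int 2\rho\kappa\,d\rho=1\Big\}.$$
With the $C^\infty$ topology, $\Pro$ is an open subset of a complete metric space, hence a Baire space. We call $\kappa$ \emph{regular} if $\{\kappa>0\}$ is an interval. Give $\Sigma$ the metric which is flat outside the neck and equals
\begin{equation}\label{eq:metric}
\frac{d\rho^2}{1-w(\rho)}+\rho^2d\vartheta^2,\qquad w(\rho)=\int_\rho^\infty 2r\kappa(r)\,dr,
\end{equation}
on the neck. Since $1-w$ has a simple zero at $r_0$, this metric is smooth. Its Gaussian curvature is $-\kappa(\rho)$. It dominates the flat metric of $\TT^2$.

Let $\Lambda$ be a finite interval of $\ZZ$, a cycle $\ZZ/N\ZZ$, or $\ZZ$ itself. A configuration consists of the positions $(q_x)_{x\in\Lambda}$ and, for each bond $e=(x,x+1)$ of $\Lambda$, a point of $\Sigma$ above $(q_x,q_{x+1})$. Let $M_\Lambda$ be the set of configurations, and write $\rho_e=\rho(q_x,q_{x+1})$ and $\kappa_e=\kappa(\rho_e)$. As $A_+\cap A_-=\emptyset$, the bonds with $\rho_e\le\eps$ are pairwise disjoint. Thus $M_\Lambda$ is locally a product, with one factor $\Sigma$ for each such bond and one factor $\TT$ for each remaining site. The product metrics agree on overlaps. For finite $\Lambda$ they make $M_\Lambda$ a closed connected manifold of nonpositive curvature.

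The Hamiltonian is the kinetic energy $H=|v|^2/2$, and the dynamics $\varphi_t$ is the geodesic flow. The equations of motion are local, so they also make sense for $\Lambda=\ZZ$. A pair with $\rho_e<\eps$ follows a geodesic of $\Sigma$. Every other particle is \emph{free} and moves with constant velocity $v_x$. A \emph{collision} is a maximal time interval during which $\rho_e<\eps$.

\subsection{Gibbs states and notation}
For finite $\Lambda$, the Gibbs state $\mu_\Lambda$ is the probability on $TM_\Lambda$ with density proportional to $e^{-\beta H}$ with respect to Liouville measure. On the cycle we write $M_N$ and $\mu_N$.

Give $x$ the label $+$, $-$ or $0$ according as $q_x$ lies in $A_+$, in $A_-$ or in neither. Under $\mu_\Lambda$ the labels have nearest neighbour weights, given by a strictly positive $3\times3$ matrix that depends continuously on $\kappa$. Given the labels, the following are independent and uniformly distributed: the points of $\Sigma$ of the pairs labelled $(+,-)$, the positions of the other particles, and the sheets of the other bonds. Given the configuration, the velocity is Gaussian with covariance $\beta^{-1}$ times the identity. The \emph{Gibbs state $\mu$ of the infinite chain} is defined by the same description, with the labels forming the corresponding stationary Markov chain. It is the local limit of the $\mu_\Lambda$, and it is mixing under lattice translations.

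We use the following notation.

\smallskip\noindent$\bullet$ If $\rho_e<\eps$, then $\Pi_e$ is the orthogonal projection onto the tangent plane of the factor $\Sigma$ of $e$, and $J_e$ is $\Pi_e$ followed by the rotation by $\pi/2$. We set $v_e=\Pi_ev$ and $n_e=J_ev$. These objects are parallel during a collision. The bond $(0,1)$ has index $0$.

\smallskip\noindent$\bullet$ The Jacobi equation reads
\begin{equation}\label{eq:jacobi}
\eta''=\K\eta,\qquad \K=\sum_e\kappa_e\,n_e\otimes n_e\ge0 .
\end{equation}

\noindent$\bullet$ $X$ is the generator of $\varphi_t$. On $\{\rho_e<\eps\}$, $V_e$ is the generator of the rotations of $v_e$. Both preserve $H$ and Liouville measure.

\smallskip\noindent$\bullet$ $\D$ is the set of real functions which, for some finite interval $\Lambda=[a,b]$, are smooth functions on $TM_\Lambda$ with compact support in $\{q_a\notin A_-,\ q_b\notin A_+\}$. Over this set, $M_\Lambda$ is locally a Riemannian factor of any longer chain. The span of $\D$ is dense in $L^p(\mu)$ for $p<\infty$. To see this, split a local function according to the nearest sites $a,b$ on either side of its support with $q_a\notin A_-$ and $q_b\notin A_+$.

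\smallskip\noindent$\bullet$ For a matrix, $\|\cdot\|$ is the Hilbert--Schmidt norm.

\subsection{Statistics of the infinite chain}
The first theorem is preparatory.

\begin{thm}\label{thm:main1}
Let $\kappa\in\Pro$.
\begin{enumerate}
\item For $\mu$-almost every initial condition, the equations of motion of the infinite chain have a unique global solution. The resulting flow $\varphi_t$ preserves $\mu$.
\item If $\kappa$ is regular, the flow of every finite interval $\Lambda$ with $|\Lambda|\ge2$ is ergodic on each surface of positive energy.
\item If $\kappa$ is regular, then in the infinite chain, almost surely, every bond has $\kappa_e>0$ at some time.
\end{enumerate}
\end{thm}

The next two theorems are the main results.

\begin{thm}\label{thm:main2}
There is a dense $G_\delta$ set $\mathcal G\subset\Pro$ such that, for every $\kappa\in\mathcal G$ and every $\beta>0$, the infinite chain $(\varphi_t,\mu)$ is ergodic.
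\end{thm}

To each collision we attach its incoming velocity $u\in\RR^2$ and its impact parameter $b\in(-\eps,\eps)$, the signed distance from the incoming line to $(\frac14,\frac34)$.

\begin{thm}\label{thm:main3}
Let $\kappa\in\mathcal G$ and $\beta>0$.
\begin{enumerate}
\item The infinite chain is mixing of all orders: for bounded measurable $f_0,\dots,f_k$,
$$\int\prod_{i=0}^kf_i\circ\varphi_{t_i}\,d\mu\longrightarrow\prod_{i=0}^k\int f_i\,d\mu\qquad\text{as }\min_{i\ne j}|t_i-t_j|\to\infty.$$
In particular, every initial law that is absolutely continuous with respect to $\mu$ converges setwise to $\mu$.
\item Let $(t_i,b_i,u_i)$ be the starting times and the data of the collisions at the bond $0$. For bounded measurable $F$, almost surely,
$$\lim_{t\to\infty}\frac1t\sum_{0\le t_i\le t}F(b_i,u_i)=\frac{\beta\,\mu(\rho_0<\eps)}{\pi\operatorname{area}(\mathcal N)}\int_{-\eps}^{\eps}\!\int_{\RR^2}F(b,u)\,|u|\,e^{-\beta|u|^2/2}\,du\,db.$$
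\end{enumerate}
\end{thm}

\begin{rem}
The size $\eps$ of the zones is fixed throughout. Genericity is meant in the same sense as for polygonal billiards in \cite{KMS86}: we do not decide whether a prescribed law lies in $\mathcal G$, and we obtain no rate of mixing. The proofs use that the lattice is one dimensional. We do not prove Fourier's law, the rare event laws of \cite{BP24}, or the classification of all regular stationary states discussed in \cite{FFL94,O19}.
\end{rem}

\subsection{An example}
Consider two balls of diameter $r_0$ whose centres run on straight tracks that cross at a right angle. The forbidden positions form the disc $\{\rho<r_0\}$, and an elastic collision is a specular reflection off this disc. Now take
$$\kappa(\rho)=c_\delta\exp\big(-\delta/(r_0+\delta-\rho)\big)\quad\text{for }\rho<r_0+\delta<\eps,$$
and $\kappa=0$ otherwise, where $c_\delta$ is the normalising constant. Along a unit speed geodesic of the neck, Clairaut's relation gives
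\begin{equation}\label{eq:clairaut}
\rho^2\frac{d\vartheta}{ds}=b,\qquad\Big(\frac{d\rho}{ds}\Big)^2=(1-w)\Big(1-\frac{b^2}{\rho^2}\Big).
\end{equation}
If $|b|>r_0+\delta$, the particles miss each other. If $|b|<r_0$ is fixed, the pair travels a distance $O(\delta)$ in $\{\rho<r_0+\delta\}$ and leaves on the other sheet with its radial velocity reversed. The sheet has no influence on the motion of the $q_x$. So hard collisions are recovered as $\delta\to0$. Theorems \ref{thm:main2} and \ref{thm:main3} apply to collision laws arbitrarily close to each of these.

\subsection{Strategy of the proofs}
Rescaling the velocities changes $\beta$ and the unit of time and nothing else, so from now on $\beta=1$.

\smallskip\noindent$\bullet$ Very slow particles cut the chain into finite pieces for a long time. This gives the dynamics and, with the ergodic theory of nonpositive curvature, Theorem \ref{thm:main1}.

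\smallskip\noindent$\bullet$ On a long cycle we write a local rotation of a velocity as $Z^--Z^+$, where $Z^+$ contracts in the future and $Z^-$ in the past. Integrating by parts against logarithmic time averages shows that invariant functions are unchanged by such rotations, provided that $\dv Z^-$ is $o(\log T)$ in $L^2$ when the time horizon is $T$.

\smallskip\noindent$\bullet$ The divergence is bounded uniformly in $N$ and $T$, apart from the contribution of very weak collisions. Adding an exponentially decaying tail to the collision law makes that contribution $o(\log T)$. Baire's theorem and a commutator argument then give Theorem \ref{thm:main2}.

\smallskip\noindent$\bullet$ The fluctuations of the energy of a long piece of the chain blur the time of observation. This turns ergodicity into mixing.

\section{Proof of Theorem \ref{thm:main1}}\label{sec:pf1}
\subsection{The infinite dynamics}
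For $t\ge1$, call $x$ a \emph{$t$-wall} if $q_x$ is within $1/16$ of $\{0,\frac12\}$ and $|v_x|\le1/(16t)$. In any solution, a $t$-wall stays outside $A_+\cup A_-$ during $[-t,t]$. During this time the sites between two consecutive walls evolve as a finite chain. We call these intervals, and the walls themselves, \emph{blocks}.

Given the other labels, a site has label $0$ with probability at least $c>0$. Hence $n$ consecutive sites contain no $t$-wall with probability at most $e^{-cn/t}$. Moreover, the marginals of $\mu$ and $\mu_N$ on $N/2$ consecutive sites differ by at most $Ce^{-cN}$ in total variation. So solutions exist and are unique almost surely, and for bounded local functions $f_i$ and $|t_i|\le t$,
\begin{equation}\label{eq:local}
\Big|\mu\Big(\prod_if_i\circ\varphi_{t_i}\Big)-\mu_N\Big(\prod_if_i\circ\varphi_{t_i}\Big)\Big|\le Ce^{-cN/t}.
\end{equation}
Since $\mu_N$ is invariant, so is $\mu$. This proves the first item.

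We record one more consequence. The blocks do not depend on $\kappa$, while their dynamics and their law, in total variation, depend continuously on $\kappa$. Therefore correlations of functions in $\D$ are continuous in $\kappa$, uniformly on bounded time intervals.

\subsection{Finite chains}
We use the following theorem \cite{Pe77,BB82,Bu83}. Let $M$ be a closed connected manifold of nonpositive curvature and dimension at least two. Consider the set of unit vectors whose geodesic has no parallel Jacobi field other than the multiples of its velocity. If this set is not empty, the restriction of the geodesic flow to it is ergodic for Liouville measure.

Call a bond \emph{silent} on a time interval if $\kappa_e=0$ throughout that interval.

\begin{lem}\label{lem:rank}
Let $\kappa$ be regular and let $\Lambda$ be a finite interval. For almost every orbit and every nondegenerate time interval, the space of parallel fields $\eta$ with $\K\eta=0$ on that interval has dimension one plus the number of silent bonds.
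\end{lem}
\begin{proof}
By regularity, $w=0$ wherever $\kappa=0$. So a particle has constant velocity except while one of its bonds passes through $\{\kappa>0\}$. For almost every orbit, these velocities and the velocities $v_e$ during the passages are nonzero at rational times, hence at all times.

During a passage, $\K\eta=0$ forces $\Pi_e\eta=\theta v_e$, and $\theta$ is constant because $\eta$ is parallel. Between passages, the $x$-component of $\eta$ is $\theta_xv_x$ with $\theta_x$ constant. By continuity each $\theta_x$ keeps one value on the whole interval, and $\theta_x=\theta_{x+1}$ unless the bond $(x,x+1)$ is silent. Conversely, every such choice of the $\theta_x$ defines a parallel field with $\K\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
We prove the second item by induction on $|\Lambda|$. A bond $e$ divides $\Lambda$ into two intervals. An orbit for which $e$ is silent on $\RR$ is also an orbit of the decoupled system, the product of the flows of these two intervals. Each factor is ergodic on its energy surfaces; for a single particle we treat the two directions of motion separately. An ergodic flow has countably many eigenvalues, so the product is ergodic unless the ratio of the two speeds lies in a countable set. Thus almost every decoupled orbit meets $\{\kappa_e>0\}$. It follows that, for almost every orbit of $\Lambda$, no bond is silent on $\RR$. Lemma \ref{lem:rank} and the quoted theorem give ergodicity.

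Suppose that the third item fails. By ergodicity under translations, almost surely there are bonds $e_1<e_2<e_3$ that are silent on $\RR$. Some fixed triple has this property with positive probability. On that event, the sites between $e_1$ and $e_3$ evolve as a finite chain in which $e_2$ is silent. Their law is absolutely continuous, and this contradicts the previous paragraph.
\end{proof}

\section{Proof of Theorem \ref{thm:main2}}\label{sec:pf2}
Fix $\psi\in\D$ supported in $\{\rho_0<r_1\}$, and put $h=V_0\psi\in\D$. Let $E_\psi(\kappa)$ be the squared $L^2(\mu)$ norm of the projection of $h$ onto the invariant functions. By the mean ergodic theorem,
$$E_\psi(\kappa)=\inf_{T>0}\mu\Big(\Big|\frac1T\int_0^Th\circ\varphi_t\,dt\Big|^2\Big).$$
Hence $E_\psi$ is upper semicontinuous on $\Pro$. We first show that it is small on a dense set.

\subsection{Stable and unstable fields}
We work on the cycle, with $N$ large. Consider a geodesic on the time interval $[0,L]$, $L\ge1$, and identify the tangent spaces along it by parallel transport. Its index form is
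$$\En(\eta)=\int_0^L\Big(|\eta'|^2+\sum_e\kappa_e\la n_e,\eta\ra^2\Big)dt .$$
Let $Q^\pm$ be the symmetric solutions of the Riccati equations
\begin{equation}\label{eq:riccati}
\mp(Q^\pm)'=1-Q^\pm\K Q^\pm,\qquad Q^-(0)=0,\quad Q^+(L)=0 .
\end{equation}
Since $\K\ge0$, they exist on $[0,L]$, and for $0<t<L$ they satisfy $0<Q^-(t)\le t$ and $0<Q^+(t)\le L-t$. Put
$$U^\pm=(Q^\pm)^{-1},\qquad G=(U^-+U^+)^{-1}.$$
The Jacobi fields that vanish at $0$ satisfy $\eta'=U^-\eta$, and those that vanish at $L$ satisfy $\eta'=-U^+\eta$. The number $\la\xi,U^+(t)\xi\ra$ is the least value of the index form on $[t,L]$ among fields with $\eta(t)=\xi$ and $\eta(L)=0$. The same holds for $U^-$ on $[0,t]$.

For fixed $t$ and $L$, these matrices are smooth functions of the state at time $t$, whose law is $\mu_N$. Let $W=\psi n_0$. In the splitting into horizontal and vertical parts, define the vector fields
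$$Z^-=(GW,\ U^-GW),\qquad Z^+=(GW,\ -U^+GW)$$
on $TM_N$. As $\K v=0$, the velocity is an eigenvector of $U^\pm$. Since $W\perp v$, both fields are tangent to the energy surfaces. So their divergences are the same for $\mu_N$ and for Liouville measure, and we may integrate by parts on each of these compact surfaces. Moreover,
\begin{equation}\label{eq:split}
Z^--Z^+=\psi V_0,\qquad \dv Z^--\dv Z^+=h .
\end{equation}

We write $\E$ for the average over $\mu_N$ and over $t$ uniform in $[0,L]$. With the convention $0/0=0$, let
$$\W=\E\Big[\frac{\kappa'(\rho_0)^2}{\kappa(\rho_0)}\,|Q^-n_0|^2\Big].$$
The following estimate is proved in section \ref{sec:aux}.

\begin{prop}\label{prop:aux}
Let $\mathcal C\subset\Pro$ be compact. Suppose there is $K$ such that every $\kappa\in\mathcal C$ satisfies $w\le K\kappa$ everywhere and $\kappa\ge1/K$ on $[r_0,r_1]$. Then there is $C$, independent of $\kappa\in\mathcal C$, of $N$ and of $L$, such that
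$$\E|GW|^2\le C,\qquad \E(\dv Z^-)^2\le C(1+\W).$$
\end{prop}

The next lemma says that $U^\pm$ have few small eigenvalues. Let $\nu^\pm_D(t)$ be the number of eigenvalues of $U^\pm(t)$ that are at most $1/D$.

\begin{lem}\label{lem:slow}
Let $\kappa^*$ be regular and $\delta>0$. There are $t_0,D\ge1$ and a neighbourhood of $\kappa^*$ with the following property. For every $\kappa$ in this neighbourhood, all sufficiently large $N$ and all $L$,
$$\mu_N(\nu_D^-(t))\le\delta N\ \text{ if }t\ge t_0,\qquad \mu_N(\nu_D^+(t))\le\delta N\ \text{ if }t\le L-t_0 .$$
\end{lem}
\begin{proof}
By time reversal it suffices to treat $U^+$. By Theorem \ref{thm:main1} and stationarity, we can choose $t_0$ so that, for $\kappa^*$, a given bond of the infinite chain is silent on $[0,t_0]$ with probability less than $\delta/2$.

Take $t$ as the origin of time. Let $S(\xi)$ be the least value of the index form on $[0,t_0]$ among fields with $\eta(0)=\xi$, with no condition at $t_0$. Then $U^+\ge S$. The quadratic form $S$ is a direct sum over the blocks defined by the $t_0$-walls. Let $F_{\kappa,D}\in[0,1]$ be the proportion of eigenvalues at most $1/D$ in the summand of the block containing the site $0$. By translation invariance,
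$$\limsup_{N\to\infty}\ \sup_{t,L}\ N^{-1}\mu_N(\nu^+_D(t))\le\mu(F_{\kappa,D}),$$
where the supremum is over $t\le L-t_0$.

Let $\kappa\to\kappa^*$ and $D\to\infty$. For a fixed initial condition, the upper limit of $F_{\kappa,D}$ is at most the proportion of zero eigenvalues for $\kappa^*$. By Lemma \ref{lem:rank}, this is almost surely the proportion of sites $x$ in the block for which $(x,x+1)$ is silent on $[0,t_0]$. By translation invariance its mean is less than $\delta/2$. The law of the block is continuous in total variation, so Fatou's lemma completes the proof.
\end{proof}

We combine this with an integration of the Riccati equation, in the spirit of \cite{Ho48}. Let $\chi:[0,\infty)\to[0,1]$ be continuous and let $\Phi(r)=\int_0^r\chi$. Differentiating $\tr\Phi(Q^-)\ge0$ and using \eqref{eq:riccati}, we get
$$\int_0^L\tr\big(\chi(Q^-)(Q^-)^2\K\big)dt\le\int_0^L\tr\chi(Q^-)\,dt .$$
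The choice $\chi=1$, and its time reversal, give
\begin{equation}\label{eq:mass}
\int_0^L\sum_e\kappa_e|Q^\pm n_e|^2dt\le NL .
\end{equation}
Next take $\chi=0$ on $[0,D]$ and $\chi=1$ on $[2D,\infty)$. Then $r^2\le4D^2+\chi(r)r^2$ and $\tr\chi(Q^-)\le\nu_D^-$. Since $\mu_N(|v|^2)=N$, in the situation of Lemma \ref{lem:slow} we obtain
\begin{equation}\label{eq:weakmass}
\E\big[1_{\{\kappa_0\le\delta/D^2\}}\,\kappa_0|Q^-n_0|^2\big]\le5\delta+t_0/L .
\end{equation}

\subsection{Hopf's argument with logarithmic averages}
\begin{lem}\label{lem:hopf}
Let $\mathcal C$ be as in Proposition \ref{prop:aux}. Suppose that $\kappa\in\mathcal C$ satisfies the conclusion of Lemma \ref{lem:slow}. Let $T\ge\max(t_0,2)$ and $L=5T$. Then
$$E_\psi(\kappa)\le C\Big(\sqrt\delta+\frac{D+\limsup_N\sqrt{\W}}{\log T}\Big),$$
where $C$ depends only on $\mathcal C$ and $\psi$.
\end{lem}
\begin{proof}
Define the future and past averages
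$$h^\pm=\frac1{\log T}\int_1^Th\circ\varphi_{\pm\tau}\,\frac{d\tau}\tau .$$
The integrals $\int_1^T\sin(\omega\tau)\,d\tau/\tau$ are bounded, and the integrals $\int_1^T\cos(\omega\tau)\,d\tau/\tau$ are bounded below, uniformly in $\omega$ and $T$. The spectral theorem therefore gives
\begin{equation}\label{eq:hilbert}
\mu_N\big(|h^+-h^-|^2\big)^{1/2}\le\frac C{\log T},\qquad E_\psi(\kappa)\le\mu(hh^+)+\frac C{\log T}.
\end{equation}
The first inequality is the boundedness of the ergodic Hilbert transform \cite{Co55}.

By Markov's inequality there is $t\in[2T,3T]$ at which both bounds of Proposition \ref{prop:aux} hold under $\mu_N$, with a larger constant. Fix this $t$. By \eqref{eq:split} and integration by parts,
\begin{equation}\label{eq:ibp}
\mu_N(hh^+)=\mu_N\big((h^+-h^-)\dv Z^-\big)-\mu_N(Z^-h^-)+\mu_N(Z^+h^+).
\end{equation}
The first term is at most $C(1+\sqrt\W)/\log T$. The other two are symmetric, and we estimate the last one.

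Let $Y(\tau)$ solve $Y'=-U^+(t+\tau)Y$ with $Y(0)=1$. The flow carries $Z^+$ to $(\eta(\tau),\eta'(\tau))$, where $\eta=YGW$. Since $YY^*\le1$,
$$\frac d{d\tau}\|Y\|^2=-2\tr(U^+YY^*)\le-\frac2D\big(\|Y\|^2-\nu^+_D(t+\tau)\big).$$
Hence $\mu_N(\|Y(\tau)\|^2)\le N(e^{-2\tau/D}+\delta)$ for $\tau\le T$.

Let $\Lambda$ be the interval on which $\psi$ is defined. Let $\Pi$ be the projection onto the local factor $M_\Lambda$ if the state at time $t+\tau$ lies in the support of $\psi$, and let $\Pi=0$ otherwise. Then
$$|Z^+(h\circ\varphi_\tau)|\le C\|\Pi Y(\tau)\|\,|GW|+C|\eta'(\tau)| .$$
The sum of the $N$ translates of $\Pi$ is at most $|\Lambda|$ times the identity. So, by translation invariance, $\mu_N(\|\Pi Y(\tau)\|^2)\le C(e^{-2\tau/D}+\delta)$. In addition,
$$\int_0^T|\eta'|^2d\tau\le\la GW,U^+GW\ra\le\la W,GW\ra\le C|GW| .$$
The Cauchy--Schwarz inequality now gives $\mu_N(|Z^+h^+|)\le C(\sqrt\delta+D/\log T)$. Finally, let $N\to\infty$ in \eqref{eq:ibp}, using \eqref{eq:local}, and apply \eqref{eq:hilbert}.
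\end{proof}

\subsection{A dense family of collision laws}
\begin{lem}\label{lem:dense}
For every $a>0$, the set $\{E_\psi<a\}$ is open and dense in $\Pro$.
\end{lem}
\begin{proof}
The set is open by upper semicontinuity. Consider the laws $\kappa^*$ such that $\{\kappa^*>0\}=[r_0,r_*)$ for some $r_*\in(r_1,\eps)$, and $\kappa^*$ is a multiple of $e^{-1/(r_*-\rho)}$ just below $r_*$. They are dense: cut off a given law near $\eps$, where it vanishes to infinite order, add a small multiple of this exponential, and normalise. Fix such a $\kappa^*$ and put $d=(\eps-r_*)/4$.

Choose a smooth $\chi_1$ with $0\le\chi_1'\le1$, $\chi_1=0$ on $[r_0,r_*]$ and $\chi_1(r_*+2d)\ge d$. Choose a smooth nonincreasing $\chi_2$ equal to $1$ on $[r_0,r_*+2d]$ and to $0$ on $[\eps,\infty)$. Let
$$\kappa^{(n)}=c_n\big(\kappa^*+e^{-\sqrt n-n\chi_1}\chi_2^2\big)\in\Pro,$$
where $c_n\to1$ is the normalising constant. Then $\kappa^{(n)}\to\kappa^*$ in $C^\infty$. The added term is nonincreasing, while $\kappa^*$ is nonincreasing near $r_*$ and positive before. So $w\le K\kappa$ holds uniformly in $n$, and Proposition \ref{prop:aux} applies to $\mathcal C=\{\kappa^*\}\cup\{\kappa^{(n)}\}_{n\ge1}$.

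We have $|(\kappa^*)'|\le C\kappa^*(1+\log^2\kappa^*)\le Cn(\kappa^*+e^{-\sqrt n})$ on $[r_0,r_*)$. Consequently $\kappa=\kappa^{(n)}$ satisfies
$$|\kappa'|\le Cn\kappa\ \text{ on }[r_0,r_*+2d],\qquad (\kappa')^2/\kappa\le Cn^2e^{-dn}\ \text{ on }[r_*+2d,\eps].$$
Given $\delta>0$, take $t_0$ and $D$ from Lemma \ref{lem:slow}, and let $n$ be large. We split $\W$ into three parts.

\smallskip\noindent$\bullet$ Where $\kappa_0>\delta/D^2$, we use $|\kappa'|\le C$ and \eqref{eq:mass}.

\noindent$\bullet$ Where $\kappa_0\le\delta/D^2$ and $\rho_0\le r_*+2d$, we use \eqref{eq:weakmass}.

\noindent$\bullet$ Where $\rho_0>r_*+2d$, we use $Q^-\le L$.

\smallskip\noindent For large $N$ this gives
$$\W\le CD^4\delta^{-2}+Cn^2(\delta+t_0/L)+Cn^2e^{-dn}L^2 .$$
Apply Lemma \ref{lem:hopf} with $T=e^{dn/3}$. We obtain
$$\limsup_{n\to\infty}E_\psi(\kappa^{(n)})\le C(1+1/d)\sqrt\delta ,$$
with $C$ independent of $\delta$. Hence $E_\psi(\kappa^{(n)})\to0$.
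\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Choose a countable family of functions $\psi$ as above which, for each interval $\Lambda$, is dense in the $C^1$ norm with supports in fixed compact sets. Let $\mathcal G$ be the set of laws that are positive on $[r_0,\eps)$ and satisfy $E_\psi=0$ for every $\psi$ in this family. By Lemma \ref{lem:dense} and Baire's theorem, $\mathcal G$ is a dense $G_\delta$ set. Its elements are regular.

Let $\kappa\in\mathcal G$ and let $f$ be a bounded real invariant function. By density and translation invariance,
\begin{equation}\label{eq:rotinv}
\mu(f\,V_e\psi)=0\quad\text{for every bond $e$ and every $\psi\in\D$ supported in }\{\rho_e<r_1\}.
\end{equation}
Also $\mu(fX\psi)=0$ for every $\psi\in\D$, because $\mu(f\,\psi\circ\varphi_t)$ does not depend on $t$.

Let $\Lambda=[-n,n]$, let $e_\pm$ be its two extreme bonds, and let $\Lambda'=[-n+2,n-2]$. Consider the open set $O_n=\{\rho_{e_-}<r_1,\ \rho_{e_+}<r_1\}\subset TM_\Lambda$. On $O_n$, the two extreme pairs interact neither with $\Lambda'$ nor with the outside. Thus $O_n$ consists of four copies of
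$$T\{\rho<r_1\}\times TM_{\Lambda'}\times T\{\rho<r_1\},$$
indexed by the sheets of the two connecting bonds. On each copy, the marginal of $\mu$ is a multiple of the product of the three Gibbs measures, and $X=X_{e_-}+X_{\Lambda'}+X_{e_+}$ is the sum of the three geodesic fields.

Let $F$ be the conditional expectation of $f$ given the state of $\Lambda$. Smooth functions with compact support in $O_n$ belong to $\D$. So $XF=0$ and, by \eqref{eq:rotinv}, $V_{e_\pm}F=0$, as distributions on $O_n$. The structure equations of a surface give $[V_e,[V_e,X]]=-X_e$ for $e=e_\pm$. Hence $X_{e_\pm}F=0$, and therefore $X_{\Lambda'}F=0$. By Theorem \ref{thm:main1}, on $O_n$ the function $F$ depends on the state of $\Lambda'$ only through its energy $H'$.

Given $\delta>0$, choose a bounded local function $f_0$ with $\mu(|f-f_0|^2)\le\delta$. For large $n$, it depends only on the state of $\Lambda'$. By the product structure,
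$$\delta\ge\mu\big(1_{O_n}|F-f_0|^2\big)\ge\mu(O_n)\,\mu_{\Lambda'}\big(\Var(f_0\mid H')\big).$$
Here $\mu(O_n)\ge c>0$ for all $n$. The variable $2H'$ is the sum of a tight term, which comes from the sites near the support of $f_0$, and of a $\chi^2$ variable with $2n-O(1)$ degrees of freedom. The latter is independent of the tight term and of $f_0$, and a bounded shift changes its law by $o(1)$ in total variation. Thus $f_0$ and $H'$ are asymptotically independent, and the last factor above tends to $\Var_\mu f_0$. It follows that $\Var_\mu f_0\le\delta/c$. As $\delta$ is arbitrary, $f$ is constant.
\end{proof}

\section{Proof of Theorem \ref{thm:main3}}\label{sec:pf3}
\begin{lem}\label{lem:dilate}
Let $f_0,\dots,f_k\in\D$ and $0=t_0<\dots<t_k=t$. As $t\to\infty$, uniformly for $r$ in bounded sets,
$$\mu\Big(\prod_if_i\circ\varphi_{(1+r/t)t_i}\Big)-\mu\Big(\prod_if_i\circ\varphi_{t_i}\Big)\longrightarrow0 .$$
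\end{lem}
\begin{proof}
By \eqref{eq:local} we may replace $\mu$ by $\mu_N$ with $N=\lfloor t^{3/2}\rfloor$. Let $S_\lambda$ multiply all velocities by $\lambda=1+r/t$. Then $\varphi_s\circ S_\lambda=S_\lambda\circ\varphi_{\lambda s}$ and $|f_i\circ S_\lambda-f_i|\le C|\lambda-1|$. The velocity is a standard Gaussian vector in $\RR^N$. So $S_\lambda$ changes $\mu_N$ by at most $C|\lambda-1|\sqrt N=O(t^{-1/4})$ in total variation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
We prove the first item by induction on $k$, the case $k=0$ being trivial. By density we may take $f_i\in\D$. Consider a sequence of times $0=t_0<\dots<t_k=t$ whose gaps tend to infinity. After passing to a subsequence, $t_i/t\to s_i$. The sets $I=\{i:s_i=0\}$ and $J=\{i:s_i>0\}$ are both nonempty. By Lemma \ref{lem:dilate}, for fixed $R$,
$$\mu\Big(\prod_if_i\circ\varphi_{t_i}\Big)=\mu\Big(F_R\prod_{i\in I}f_i\circ\varphi_{t_i}\Big)+o(1),\qquad F_R=\frac1R\int_0^R\prod_{j\in J}f_j\circ\varphi_{t_j+s_jr}\,dr .$$
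By the induction hypothesis, $\mu(F_R)\to\prod_{j\in J}\mu(f_j)$ and
$$\mu(F_R^2)\longrightarrow\frac1{R^2}\int_0^R\!\!\int_0^R\prod_{j\in J}\mu\big(f_j\,f_j\circ\varphi_{s_j(r-r')}\big)\,dr\,dr' .$$
As $R\to\infty$, the right hand side tends to $\prod_{j\in J}\mu(f_j)^2$. This follows from Theorem \ref{thm:main2} if $|J|=1$, and from the case $k=1$ otherwise. Hence $F_R$ can be replaced by $\prod_{j\in J}\mu(f_j)$, with an error that is small for large $R$. The induction hypothesis applied to $I$ finishes the proof of the first item.

In particular $\varphi_1$ is ergodic. By Birkhoff's theorem, the limit in the second item exists and is the mean per unit time. This mean is the flux of $\mu$ through the two boundary circles of the neck, weighted by $F$. On the neck, the position of the pair has the constant density $\mu(\rho_0<\eps)/\operatorname{area}(\mathcal N)$, and its velocity is Gaussian. The flux element on each circle is $|u|\,db\,du$. This gives the stated formula.
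\end{proof}

\section{An auxiliary uniform bound on the unstable divergence}\label{sec:aux}
In this section we prove Proposition \ref{prop:aux}. Constants depend only on $\mathcal C$ and $\psi$. We discard the null set of orbits on which a free particle or a colliding pair is at rest.

\subsection{Trace identities}
The matrices
$$P=(Q^-+Q^+)^{-1}=U^-GU^+,\qquad B=PQ^+=U^-G,\qquad G=Q^-PQ^+$$
are smooth on $[0,L]$. We have $P\ge1/L$, and $G$ and $B-B^*$ vanish at both endpoints. The eigenvalues of $B$ lie in $[0,1]$. From \eqref{eq:riccati},
\begin{equation}\label{eq:ode}
G'=B+B^*-1,\qquad B'=\K G-P,\qquad P'=\K(1-B^*)-B\K .
\end{equation}
Hence $(\tr G^2)''=2\|G'\|^2+4\tr(\K G^2)-4\tr(GP)$. The left hand side has integral zero, and $\tr(GP)=\tr(B-B^2)\le N/4$. Moreover $2\|B\|^2\le\|B+B^*\|^2=\|G'+1\|^2$, because $\tr B^2\ge0$. Therefore, along every orbit,
\begin{equation}\label{eq:trace}
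\int_0^L\Big(\|B\|^2+\sum_e\kappa_e|Gn_e|^2\Big)dt\le CNL .
\end{equation}
Since $\kappa_0\ge1/K$ on the support of $\psi$, translation invariance gives $\E|GW|^2\le C$. This is the first bound of the proposition.

\subsection{A formula for the divergence}
For $\eta\in H^1_0([0,L])$ define
\begin{equation}\label{eq:c}
c(\eta)=\int_0^L\sum_e\Big(d\kappa_e(\eta)\la n_e,Gn_e\ra+2\kappa_e\la J_e\eta',Gn_e\ra\Big)dt+2\int_0^L\tr\big(B\,\mathrm R(v,\eta)\big)dt .
\end{equation}
Here $\mathrm R$ is the curvature tensor. Up to a sign, $\mathrm R(v,\eta)=\sum_e\kappa_e\la n_e,\eta\ra J_e$. Let $G(\cdot,\cdot)$ be the Dirichlet Green function of $-d^2/dt^2+\K$, so that $G(t,t)=G(t)$. Let $\nabla^hW$ and $\nabla^vW$ be the horizontal and vertical derivatives of $W$.

\begin{lem}\label{lem:div}
At time $t\in(0,L)$,
$$\dv Z^-=\tr(G\,\nabla^hW)+\tr(\nabla^vW\,B)-c\big(G(\cdot,t)W\big).$$
\end{lem}
\begin{proof}
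We work in the universal cover and fix the position at time $0$. Given an initial velocity $u$, follow the geodesic up to time $t$, apply the flow of $\psi V_0$ for a time $s$, and follow the new geodesic up to time $L$. Let $F_s(u)$ be the final position. The map $F_0$ is a diffeomorphism. So for small $s$ we can define $u_s$ locally by $F_s(u_s)=F_0(u)$.

The variation field of the resulting broken geodesics vanishes at $0$ and $L$, and its derivative jumps by $W$ at time $t$. Hence it equals $\xi=-G(\cdot,t)W$. Thus $\varphi_t$ carries the vertical field $\partial_su_s|_{s=0}$ to $-Z^-$. Since $\varphi_t$ preserves Liouville measure and $DF_s(u_s)Du_s=DF_0(u)$,
$$\dv Z^-=-\partial_s\log\det Du_s\big|_{s=0}=\partial_s\log|\det DF_s(u_s)|\,\big|_{s=0}.$$

Transport a fixed orthonormal frame from time $0$ along each broken geodesic. In these frames $DF_s(u_s)=\mathcal J_s(L)$, where $\mathcal J_s''=\K_s\mathcal J_s$, $\mathcal J_s(0)=0$ and $\mathcal J_s'(0)=1$. At time $t$, the derivative $\mathcal J_s'$ jumps by $s(\nabla^hW+\nabla^vW\,U^-)\mathcal J_0+O(s^2)$. Variation of constants gives
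$$\partial_s\log\det\mathcal J_s(L)\big|_{s=0}=\tr\big(G(t)(\nabla^hW+\nabla^vW\,U^-)\big)+\int_0^L\tr(G\,\partial_s\K_s)\,dt' .$$
The covariant derivative of the frame in $s$ is an antisymmetric matrix $\Omega$ with $\Omega'=\mathrm R(v,\xi)$. Since $\nabla_sv=\xi'$, \eqref{eq:jacobi} gives
$$\partial_s\K_s=\sum_e\Big(d\kappa_e(\xi)\,n_e\otimes n_e+\kappa_e\big(J_e\xi'\otimes n_e+n_e\otimes J_e\xi'\big)\Big)+[\K,\Omega].$$
By \eqref{eq:ode}, $\tr(G[\K,\Omega])=-\tr((B-B^*)'\Omega)$, whose integral is $2\int\tr(B\Omega')$. So $\int\tr(G\,\partial_s\K_s)=c(\xi)$, as required.
\end{proof}

For a linear functional $\ell$ on $H^1_0$, let $|\ell|_*=\sup\{|\ell(\eta)|:\En(\eta)\le1\}$. Call $\ell$ \emph{extensive} if $\mu_N(|\ell|_*^2)\le CNL$.

By \eqref{eq:trace} and the Cauchy--Schwarz inequality, the second and third terms of \eqref{eq:c} are extensive. In the first term, write
$$\Pi_e\eta=\theta_ev_e+\la\hat n_e,\eta\ra\hat n_e,\qquad \hat n_e=n_e/|v_e| .$$
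We have $|d\kappa_e(\hat n_e)|\le|\kappa'(\rho_e)|$, and $\la\hat n_e,Gn_e\ra\le|Q^-n_e|$ because $G\le Q^-$. So the normal component contributes a functional $\ell$ with $\mu_N(|\ell|_*^2)\le NL\,\W$.

The tangential component contributes $\sum_e\int\theta_e\dot\kappa_e\la n_e,Gn_e\ra\,dt$. We integrate by parts on each collision. There are no boundary terms, since $\kappa_e$ vanishes at the ends of a collision and $G$ vanishes at $0$ and $L$. As $|\theta_e'|\le|\Pi_e\eta'|/|v_e|$, the term containing $\theta'_e$ is extensive by \eqref{eq:trace}. Put $p_e=\tr(\Pi_eP)$. By \eqref{eq:ode}, $p_e'=-\kappa_e\la n_e,G'n_e\ra$. So the remaining term is
$$\Theta(\eta)=\sum_\alpha\int_\alpha\theta_e\,dp_e ,$$
where $\alpha$ runs over the collisions, restricted to $[0,L]$, and $e$ is the bond of $\alpha$.

\subsection{The tangential term}
The index form controls $\theta_e'$ but not $\theta_e$ itself. We must therefore sum by parts along the paths of the particles. Doing this directly would produce factors $1/v_x$, which are not square integrable. We avoid them by passing the contribution of a slow particle to a faster neighbour.

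\begin{lem}\label{lem:theta}
The functional $\Theta$ is extensive.
\end{lem}
\begin{proof}
For a free particle put $p_x=\la\partial_{q_x},P\partial_{q_x}\ra$. By \eqref{eq:ode}, $p_x$ is constant during a free flight. At both ends of a collision of $x$ and $x+1$ we have $p_e=p_x+p_{x+1}$.

\smallskip\noindent\emph{Step 1: a bound on $P$.}
Say that $x$ \emph{points to} $x+1$ if $q_x\in(0,\frac12)$, and to $x-1$ if $q_x\in(\frac12,1)$. Colliding particles point to each other. A \emph{path} is a sequence $\mathbf x=(x_0,\dots,x_j)$, $j\ge0$, of distinct sites, each pointing to the next. It is \emph{closed} if $q_{x_j}\in\{0,\frac12\}$, or if $j\ge1$ and $x_j$ points to $x_{j-1}$. We claim that
\begin{equation}\label{eq:pbound}
p_{x_0}\le\frac1L+C_0\max_i|v_{x_i}|,\qquad 0\le\Pi_e\Big(P-\frac1L\Big)\Pi_e\le C_0|v_e| .
\end{equation}
The first inequality is for a closed path of free particles. The second holds during a collision, ends included.

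Let $s$ be the largest speed on the path, or $s=|v_e|$ in the second case. Each particle involved is at distance more than $1/8$ from every zone that faces a neighbour to which it does not point. So for a time $1/(12s)$, in the past and in the future, these particles can collide only within the last pair, and their speeds stay below $\sqrt2s$. Let $\xi$ be the parallel extension of $\partial_{q_{x_0}}$, or of a unit vector in the range of $\Pi_e$. During this time $\la\xi,\K\xi\ra\le Cs^2$.

Now $\la\xi,P\xi\ra=\min_a\{\la a,U^-a\ra+\la a+\xi,U^+(a+\xi)\ra\}$. This is the least index of a field that vanishes at $0$ and $L$ and jumps by $\xi$ at the given time $t$. If $L\le1/(12s)$, use the field $(1_{\{t'>t\}}-t'/L)\xi$. Otherwise use a linear multiple of $\xi$ supported on an interval of length $1/(24s)$ adjacent to $t$. This proves \eqref{eq:pbound}.

\smallskip\noindent\emph{Step 2: loads.}
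Let $\chi:\RR\to[0,1]$ be smooth and even, with $\chi(r)=1$ for $|r|\le1/(4C_0)$ and $\chi(r)=0$ for $|r|\ge1/(2C_0)$. Let $\varpi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Put $\hat p_x=p_x\varpi(Lp_x)$. For a path $\mathbf x$ define
$$a_{\mathbf x}=\hat p_{x_0}\prod_{i<j}\chi(v_{x_i}/p_{x_0}),\qquad l_{\mathbf x}=a_{\mathbf x}\big(1-\chi(v_{x_j}/p_{x_0})\big).$$
These are the part of $\hat p_{x_0}$ that reaches $x_j$ and the part that stays there. By \eqref{eq:pbound},
\begin{equation}\label{eq:closed}
l_{\mathbf x}=a_{\mathbf x}\quad\text{if $\mathbf x$ is closed.}
\end{equation}

Let $j\ge1$, and consider a time interval during which $x_{j-1}$ and $x_j$ do not collide with each other. If $\mathbf x$ is a path with $a_{\mathbf x}\ne0$ at one time of this interval, then it is a path throughout, and $a_{\mathbf x}$ is constant. Indeed, as long as $\mathbf x$ is a path, the particles $x_0,\dots,x_{j-1}$ are free, so $a_{\mathbf x}$ does not change. It can stop being a path only when some $x_i$, $i<j$, reaches $\{0,\frac12\}$. For the least such $i$, the path $(x_0,\dots,x_i)$ is then closed, and \eqref{eq:closed} forces $a_{\mathbf x}=0$.

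The \emph{load} $l_y$ of a free particle $y$ is the sum of $l_{\mathbf x}$ over the paths that end at $y$. By the last paragraph, it is constant during a free flight of $y$.

Consider a collision of $y$ and $z$. At either end of it, the paths that end at $y$ or $z$ come in pairs: a path that contains only one of these sites, and its extension to the other, which is closed. By \eqref{eq:closed}, a pair contributes to $l_y+l_z$ the amount $a_{\mathbf x}$ of its shorter member. Except for the paths $(y)$ and $(z)$, these amounts are the same at both ends of the collision. Writing $\Delta$ for the change over the collision, we obtain
\begin{equation}\label{eq:balance}
\Delta(l_y+l_z)=\Delta(\hat p_y+\hat p_z).
\end{equation}

\smallskip\noindent\emph{Step 3: summation by parts.}
Define a field $\sigma$ along the orbit as follows. Its component on a free particle is $\sigma_y=l_y/v_y$. On a colliding pair it is the parallel transport of its value at the start of the collision. For a collision in progress at time $0$ we transport the final value backwards instead, and for one that covers $[0,L]$ we take zero. Then $\sigma$ is parallel, except for a jump $j_\alpha$ at the end $t_\alpha$ of each \emph{complete} collision, that is, one contained in $(0,L)$.

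Let $m_y$ be the number of paths that end at $y$. The function $\tilde\chi(r)=(1-\chi(r))/r$ is bounded, so $|l_{\mathbf x}/v_{x_j}|\le C$. Together with the persistence of paths in Step 2, this gives
$$|\sigma|^2\le C\sum_ym_y^2,\qquad |j_\alpha|\le C(m_y+m_z)\ \text{ at every time of }\alpha ,$$
where $y,z$ are the particles of $\alpha$. Given the other labels, a site has label $0$ with probability at least $c$, and it then points either way with probability $1/2$. So $m_y$ has exponential tails, uniformly in $N$. The same is true conditionally on the state of a colliding pair.

We have $0=\int\la\sigma,\eta'\ra\,dt+\sum_\alpha\la j_\alpha,\eta(t_\alpha)\ra$. By \eqref{eq:balance}, $\la j_\alpha,v_e\ra=\Delta(\hat p_y+\hat p_z)$. Next we integrate $\int_\alpha\theta_e\,dp_e$ by parts. By \eqref{eq:pbound}, the oscillation of $p_e$ on $\alpha$ is at most $C|v_e|$. An incomplete collision gives no boundary term, because $\eta$ vanishes at $0$ and $L$. A complete one gives $\theta_e(t_\alpha)\Delta p_e$. Finally $|p_x-\hat p_x|\le3/L$. Altogether,
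\begin{equation}\label{eq:four}
\begin{split}
|\Theta(\eta)|\le{}& C\sum_\alpha\int_\alpha|\Pi_e\eta'|\,dt+\int_0^L|\sigma|\,|\eta'|\,dt\\
&+\frac CL\sum_{\alpha\text{ complete}}\frac{|\Pi_e\eta(t_\alpha)|}{|v_e|}+\sum_{\alpha\text{ complete}}|j_\alpha|\,|\la\hat n_e,\eta(t_\alpha)\ra| .
\end{split}
\end{equation}
We bound each term by $R\,\En(\eta)^{1/2}$ with $\mu_N(R^2)\le CNL$. For the first two terms this is immediate.

Let $\tau_\alpha\le L$ be the duration of $\alpha$. As in section \ref{sec:pf3}, the collisions at a bond start with intensity at most
\begin{equation}\label{eq:flux}
C|u|e^{-|u|^2/2}\,du\,db\,dt ,
\end{equation}
and the law of the other particles at that moment does not depend on $(b,u)$.

For the third term, Poincar\'e's inequality gives
$$\sum_\alpha\tau_\alpha|\Pi_e\eta(t_\alpha)|^2\le2\int_0^L\big(|\eta|^2+L^2|\eta'|^2\big)dt\le CL^2\En(\eta).$$
So we can take $R^2=C\sum_\alpha(\tau_\alpha|v_e|^2)^{-1}$. By \eqref{eq:clairaut}, the length $\tau_\alpha|v_e|$ is at least $c\sqrt{\eps-|b|}$. Hence \eqref{eq:flux} gives $\mu_N(R^2)\le CNL$.

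For the fourth term, let $k_\alpha=\int_\alpha\kappa_e|v_e|\,dt$. This number depends only on $|b|$. Averaging over $\alpha$ with weight $\kappa_e$, we get
$$\la\hat n_e,\eta(t_\alpha)\ra^2\le2\Big(\frac1{k_\alpha|v_e|}+\tau_\alpha\Big)\int_\alpha\big(|\Pi_e\eta'|^2+\kappa_e\la n_e,\eta\ra^2\big)dt .$$
The sum $\sum_\alpha\tau_\alpha|j_\alpha|^2$ is at most $C\int\sum_ym_y^2\,dt$. It remains to prove that $j_\alpha=0$ when $k_\alpha=0$, and that
\begin{equation}\label{eq:goal}
\mu_N\Big(\sum_\alpha\frac{|j_\alpha|^2}{k_\alpha|v_e|}\Big)\le CNL .
\end{equation}

\smallskip\noindent\emph{Step 4: weak collisions produce small jumps.}
In the basis $(\partial_{q_y},\partial_{q_z})$, parallel transport through $\alpha$ differs from the identity by at most $Ck_\alpha$. If $|b|<r_0$ this is trivial, since the pair crosses the whole neck and $k_\alpha\ge c$. If $|b|>r_0$, the pair stays on one sheet, and parallel transport is the rotation by the angle of deflection. Comparing \eqref{eq:clairaut} with the case $w=0$, we find that the size of this angle is
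$$\int\frac{|b|}{\rho^2}\big(1-\sqrt{1-w}\big)\,ds\le\frac1{r_0}\int w\,ds\le\frac K{r_0}k_\alpha .$$
In particular, $v_y$ and $v_z$ change by at most $Ck_\alpha|v_e|$.

Next let $\xi$ be the parallel transport of $\partial_{q_y}$. Using \eqref{eq:ode} and $\xi=Q^-P\xi+Q^+P\xi$,
$$\la\xi,P\xi\ra'=\kappa_e\big(\la n_e,Q^-P\xi\ra^2-\la n_e,Q^+P\xi\ra^2\big).$$
Since $Q^\pm\le P^{-1}$, we have $\la n_e,Q^\pm P\xi\ra^2\le\la n_e,Q^\pm n_e\ra\la\xi,P\xi\ra$. So $\log\la\xi,P\xi\ra$ changes by at most
$$\lambda_\alpha=\int_\alpha\kappa_e\la n_e,(Q^-+Q^+)n_e\ra\,dt .$$
By \eqref{eq:pbound}, the final value of $\la\xi,P\xi\ra$ differs from the final value of $p_y$ by at most $Ck_\alpha|v_e|$. The same statements hold for $z$.

Up to exchanging $y$ and $z$, each term of $\sigma_y$ or $\sigma_z$ is a factor in $[0,1]$, unchanged by the collision, times
$$\varpi(Lp)\,\tilde\chi(v_y/p)\qquad\text{or}\qquad\varpi(Lp)\,\chi(v_z/p)\,\tilde\chi(v_y/p),$$
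where $p=p_{x_0}$. These functions are bounded, and so are their derivatives with respect to $\log|v_y|$, $\log|v_z|$ and $\log p$. Their derivative in $p$ is at most $C/\min(|v_y|,|v_z|)$. The number $p$ changes only in the four terms with $x_0\in\{y,z\}$.

Let $\gamma=\min(|v_y|,|v_z|)/|v_e|$ at the start of the collision. If $k_\alpha/\gamma$ is small, then $v_y$ and $v_z$ keep their signs and have relative changes $O(k_\alpha/\gamma)$, and we use the derivative bounds. Otherwise we use boundedness. In both cases,
$$|j_\alpha|\le C(m_y+m_z)\min(1,k_\alpha/\gamma)+C\lambda_\alpha ,$$
with $m_y$ and $m_z$ evaluated at the start. In particular $j_\alpha=0$ if $k_\alpha=0$.

By the Cauchy--Schwarz inequality and \eqref{eq:mass},
$$\sum_\alpha\frac{\lambda_\alpha^2}{k_\alpha|v_e|}\le2\int_0^L\sum_e\kappa_e\big(|Q^-n_e|^2+|Q^+n_e|^2\big)dt\le4NL .$$
Under \eqref{eq:flux}, the direction $\phi$ of $u$ is uniform and independent of $b$, and $\gamma=\min(|\cos\phi|,|\sin\phi|)$. For every $k>0$,
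$$\int_0^{2\pi}\min(1,k/\gamma)^2\,d\phi\le Ck .$$
This cancels the factor $1/k_\alpha$ in \eqref{eq:goal}, and the factor $1/|v_e|$ is cancelled by \eqref{eq:flux}. Since $m_y+m_z$ has a bounded conditional second moment, \eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:aux}]
The first bound was obtained from \eqref{eq:trace}. For the second we use Lemma \ref{lem:div}. The field $n_0$ is horizontally parallel, and the range of $\nabla^vW$ lies in that of $\Pi_0$. So the two traces in that lemma vanish outside the support of $\psi$, and on it they are bounded by $C|Gn_0|+C\|B\Pi_0\|$. By \eqref{eq:trace} and translation invariance, their mean square is at most $C$.

By Lemma \ref{lem:theta} and the estimates that precede it,
$$\mu_N(|c|_*^2)\le CNL(1+\W).$$
Let $\zeta\in H^1_0$ represent $c$ in the inner product defined by $\En$. Then $\En(\zeta)=|c|_*^2$ and
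$$c\big(G(\cdot,t)W\big)=\la\zeta(t),W\ra=\psi\,\la n_0,\zeta(t)\ra .$$
The field $\zeta$ depends neither on $t$ nor on the choice of the bond $0$. Hence, by translation invariance,
$$\E\big[c(G(\cdot,t)W)^2\big]\le C\,\E\big[\kappa_0\la n_0,\zeta\ra^2\big]\le\frac C{NL}\,\mu_N\big(\En(\zeta)\big)\le C(1+\W).\qedhere$$
\end{proof}

\end{document}
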